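\documentclass[10pt,oneside]{amsart}
\usepackage[centering,letterpaper]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\DD}{\mathfrak D}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Uu}{\mathcal U}
\newcommand{\uE}{\underline{E}}
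\newcommand{\uB}{\underline{B}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Gluck twins and the complement problem for projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a knotted projective plane in the 4--sphere need not be determined by its complement, so that Price's 1977 bound of two projective planes per complement is sharp. We obtain infinitely many pairs of examples by cut-and-paste operations on 2--knots, and we tell the members of a pair apart using an element of $\pi_4(S^3)$. The two members have the same branched double cover, and both can be read off from a single doubly pointed trisection diagram.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By a \emph{projective plane} in a 4--manifold $X$ we mean a smoothly embedded copy $\Pp$ of $\RP^2$, and by a \emph{2--knot} a smoothly embedded 2--sphere. The \emph{exterior} $E_\Ss$ of a surface $\Ss\subset X$ is the complement of an open tubular neighborhood, and the \emph{group} of $\Ss$ is $\pi_1(E_\Ss)$. In this paper we use surgery on 2--knots to settle the complement problem for projective planes: does the exterior of $\Pp\subset S^4$ determine the pair $(S^4,\Pp)$?

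Gluck proved that at most two 2--knots in $S^4$ share an exterior~\cite{Glu}, and Cappell and Shaneson~\cite{CS} and Gordon~\cite{Gor} showed that two can occur. Price then found the counterpart of Gluck's theorem.

\begin{theorem}[\cite{Pri}]\label{thm:price}
Up to homeomorphism of pairs, at most two projective planes in $S^4$ have a given exterior.
\end{theorem}

The regluing responsible for the second candidate is now called the Price twist. It has been studied as a source of homotopy 4--spheres~\cite{KSTY,KM,Nay}, but to our knowledge no two inequivalent projective planes in $S^4$ with the same exterior have been found. We show that there are many.

\begin{thmx}\label{thm:main}
Let $k\subset S^3$ be a hyperbolic knot other than the figure-eight, and let $e=\pm2$. There are projective planes $\Pp_k$ and $\Pp_k'$ in the standard $S^4$, both of normal Euler number $e$, with the following properties.
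\begin{enumerate}
\item The exteriors of $\Pp_k$ and $\Pp_k'$ are diffeomorphic.
\item No homeomorphism of $S^4$ takes $\Pp_k$ to $\Pp_k'$.
\item The group of $\Pp_k$ determines $k$ up to mirror image.
\end{enumerate}
In particular, the bound in Theorem~\ref{thm:price} is attained by infinitely many exteriors.
\end{thmx}

Passing to branched double covers does not separate these planes, which has a consequence for group actions.

\begin{corox}\label{coro:cover}
The double covers of $S^4$ branched along $\Pp_k$ and $\Pp_k'$ are diffeomorphic. The two covering involutions are smoothly conjugate on the complements of their fixed sets, but they are not topologically conjugate.
\end{corox}

Our setup resembles the treatment of surgery on 2--knots by Gay and Meier~\cite{GM}. They hold the exterior of a 2--knot fixed and describe each surgery as the choice of a standard cap for it. The two 2--knots with a given exterior, which they call \emph{Gluck twins}, come from two caps that appear in a trisection diagram as a pair of disks and as a twisted annulus. These caps are told apart on a model: glued to each other, they form the twisted $S^2$--bundle over $S^2$.

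We place a cross-cap inside the cap; that is, we sum the twins $\Kk$ and $\Kk'$ with an unknotted projective plane $\Uu$. The resulting planes have a group $G$ in which the meridian has finite order, and this gives a canonical map from the closed ambient manifold to $\uB G$, the orbit space of the classifying space for proper $G$--actions. The map is constant on the cap. It therefore comes from a map $q_\Kk\colon E_\Kk/\partial E_\Kk\to\uB G$ shared by the twins, and the model tells us what happens when the cap is changed. The outcome is the following criterion. Here a map $\uB G\to S^3$ is \emph{characteristic} if the automorphisms of $G$ preserve it up to homotopy and reflection, and \emph{degree} refers to third cohomology. Full definitions are given in Sections~\ref{sec:twins} and~\ref{sec:invariant}.

\begin{thmx}\label{thm:criterion}
Let $(X,\Kk)$ and $(X',\Kk')$ be Gluck twins in homotopy 4--spheres, let $\mu$ be a meridian of $\Kk$, and let $G=\pi_1(E_\Kk)/\ncl{\mu^2}$.
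\begin{enumerate}
\item The exteriors of $\Kk\#\Uu$ and $\Kk'\#\Uu$ are diffeomorphic, with fundamental group $G$.
\item If $r\circ q_\Kk$ has odd degree for some characteristic map $r\colon\uB G\to S^3$, then the pairs $(X,\Kk\#\Uu)$ and $(X',\Kk'\#\Uu)$ are not homeomorphic.
\end{enumerate}
\end{thmx}

Replacing one of the two points of a doubly pointed trisection diagram $\DD$ by a small triangle gives a diagram $\DD^\triangle$ for a projective plane in 2--bridge position. In this way the diagrams of~\cite{GM} also describe our examples.

\begin{corox}\label{coro:diagrams}
Let $\DD$ be a doubly pointed trisection diagram for a 2--knot in a homotopy 4--sphere, and let $\DD'$ be the diagram obtained from $\DD$ by inserting a twisted annulus. Then $\DD^\triangle$ and $(\DD')^\triangle$ describe projective planes with diffeomorphic exteriors. Each pair in Theorem~\ref{thm:main} arises in this way.
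\end{corox}

Diagrams are needed only for this corollary; elsewhere we work directly with the exteriors and caps that they encode. Several other ingredients have predecessors. Part~(1) of Theorem~\ref{thm:criterion} is in essence the theorem of Katanaga, Saeki, Teragaito, and Yamada that Gluck surgery on $\Kk$ is a Price twist on $\Kk\#\Uu$~\cite{KSTY}, which Naylor reproved with trisection diagrams~\cite{Nay}. We include a short proof. Our 2--knots are satellites, and Gluck surgery on satellites was studied by Kim~\cite{Kim}. The use of an odd order symmetry to detect a change of framing goes back to Gordon~\cite{Gor} and Plotnick~\cite{Plo}. What is new here is an invariant that survives the relation $\mu^2=1$, together with knots on which it is effective. That relation turns the groups of the examples in~\cite{CS} and~\cite{Gor} into finite groups; see Example~\ref{ex:classical}.

\subsection*{Organization}
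In Section~\ref{sec:twins}, we review Gluck twins and their diagrams and compare maps from the two ambient manifolds to $S^3$. In Section~\ref{sec:gluing}, we prove a gluing lemma and apply it to projective planes and to spun knots. In Section~\ref{sec:invariant}, we define the invariant and prove Theorem~\ref{thm:criterion}. In Section~\ref{sec:construction}, we build the planes $\Pp_k$ and $\Pp_k'$ and prove Theorem~\ref{thm:main} and the two corollaries. We end with further examples and a question in Section~\ref{sec:examples}.

\section{Gluck twins and their diagrams}\label{sec:twins}

In this section, we fix notation for Gluck surgery and record its effect on framed circles. All 4--manifolds are smooth and oriented. We use the following standard objects:
\begin{itemize}
\item $V=S^2\times D^2$ is the \emph{cap}, and $S^2\times\{0\}$ is its \emph{core};
\item $S^4=V\cup_{\mathrm{id}}(B^3\times S^1)$, and $m=\{0\}\times S^1$ is a meridian of the core; and
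\item $\tau$ is the diffeomorphism of $B^3\times S^1$, or of $S^2\times S^1$, that rotates the fiber over $\theta\in S^1$ through the angle $\theta$ about a fixed axis.
\end{itemize}
The map $\tau$ is isotopic to its inverse.

\begin{definition}
Let $\Kk$ be a 2--knot in a homotopy 4--sphere $X$, and write $X=E_\Kk\cup_{\mathrm{id}}V$, with $\Kk$ the core of $V$. The \emph{Gluck twin} of $(X,\Kk)$ is the pair $(X',\Kk')$, where $X'=E_\Kk\cup_\tau V$ and $\Kk'$ is again the core of $V$.
\end{definition}

The manifold $X'$ is a homotopy 4--sphere~\cite{Glu}. We orient it so that the orientations of $X$ and $X'$ agree on $E_\Kk$.

A \emph{doubly pointed trisection diagram} $\DD=(\Sigma;\alpha,\beta,\gamma,\mathbf x_+,\mathbf x_-)$ for $(X,\Kk)$ records a trisection of $X$ in which $\Kk$ meets each sector in one trivial disk, each handlebody in one trivial arc, and the central surface $\Sigma$ in the points $\mathbf x_\pm$. Every 2--knot has such a diagram~\cite{MZ2}. Deleting small disks about $\mathbf x_\pm$ gives a relative trisection diagram $\DD^\circ$ for $E_\Kk$, whose two boundary circles are joined by arcs $\mathfrak a$, $\mathfrak b$, and $\mathfrak c$ chosen as in~\cite[Subsection~4.1]{GM}. The \emph{twisted annulus} $\DD_{\mathfrak a}$ is an annulus with three spanning arcs, in which the $\mathfrak a$--arc differs from the other two by a Dehn twist.

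\begin{theorem}[{\cite[Lemma~5.5 and Subsection~5.4]{GM}}]\label{thm:GM}
The diagram $\DD'=\DD^\circ\cup\DD_{\mathfrak a}$, with two points placed as in~\cite{GM}, is a doubly pointed trisection diagram for $(X',\Kk')$.
\end{theorem}

\subsection{Maps to the 3--sphere}

We have $H^3(E_\Kk,\partial E_\Kk)\cong H_1(E_\Kk)\cong\Z$. So a map $f\colon E_\Kk/\partial E_\Kk\to S^3$ acts on third cohomology as multiplication by $\pm d$ for some $d\geq0$, which we call the \emph{degree} of $f$. Crushing the cap gives maps from both $X$ and $X'$ onto $E_\Kk/\partial E_\Kk$. We denote their compositions with $f$ by $f_X$ and $f_{X'}$.

\begin{lemma}\label{lem:parity}
The map $\tau$ interchanges the two spin structures on $S^2\times S^1$. If $f\colon E_\Kk/\partial E_\Kk\to S^3$ has odd degree, then exactly one of $f_X$ and $f_{X'}$ is null-homotopic.
\end{lemma}

\begin{proof}
As in~\cite[Lemma~5.5]{GM}, we compare the two caps by gluing them together. The result $V\cup_\tau V$ is the twisted $S^2$--bundle over $S^2$, which is not spin, and this proves the first claim. Let $\mathfrak s$ and $\mathfrak s'$ be the restrictions to $E_\Kk$ of the unique spin structures on $X$ and $X'$. They disagree on $\partial E_\Kk$. Hence their difference is the nonzero element of $H^1(E_\Kk;\Z_2)\cong\Z_2$, which is the mod 2 linking number with $\Kk$.

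A framing of an oriented circle $c$, together with its tangent vector, trivializes the ambient tangent bundle along $c$. Put $\mathfrak s(c)=1$ if this trivialization induces $\mathfrak s$, and $\mathfrak s(c)=0$ otherwise. Extend this to framed 1--manifolds by summing over components mod 2. The Pontryagin--Thom construction assigns to a framed 1--manifold $c\subset E_\Kk$ the element $\mathfrak s(c)$ of $[X,S^3]\cong\pi_4(S^3)\cong\Z_2$. Indeed, the components of $c$ can be isotoped in $X$ to round circles in disjoint balls, and there this is the usual description of $\pi_4(S^3)$. The same holds for $X'$ and $\mathfrak s'$.

Homotope $f$ to be smooth near the preimage $c$ of a regular value other than $f(\partial E_\Kk)$. The framed 1--manifold $c\subset E_\Kk$ represents both $f_X$ and $f_{X'}$. By Poincar\'e duality, its linking number with $\Kk$ is the degree of $f$, up to sign. This is odd, so $\mathfrak s(c)\neq\mathfrak s'(c)$.
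\end{proof}

\begin{remark}
The change of spin structure is visible in the twisted annulus. A spin structure on a trisected 4--manifold gives a quadratic form $\mathfrak q$ on $H_1(\Sigma;\Z_2)$~\cite{Joh}, and $\mathfrak q$ vanishes on the curves of the diagram. Let $\delta$ be a boundary circle of $\DD^\circ$. In $\DD$ it bounds a disk, so $\mathfrak q(\delta)=0$. In $\DD'$, after handleslides, the new $\alpha$--curve is homologous to $b+\delta$, where $b$ is the new $\beta$--curve. Since $b\cdot\delta=1$, this forces $\mathfrak q(\delta)=1$.
\end{remark}

\section{Gluing 2--knot exteriors along circles}\label{sec:gluing}

In this section, we replace a neighborhood of a circle by the exterior of a 2--knot. There are two ways to do so, and we give a condition under which they have the same result.

\begin{definition}
Let $Y\subset S^4$ be a compact, connected 4--dimensional submanifold, and let $w$ be an oriented circle in its interior. Since $w$ is isotopic to $m$ in $S^4$, we can identify a tubular neighborhood $\nu(w)$ with $B^3\times S^1$ so that the rest of $S^4$ is $V$, attached by the identity. For a 2--knot $\Aa$ in a homotopy 4--sphere and $\varepsilon\in\{0,1\}$, let
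$$Y_\varepsilon(w,\Aa)=\big(Y\setminus\operatorname{int}\nu(w)\big)\cup_{\tau^\varepsilon}E_\Aa.$$
\end{definition}

For example, $S^4_0(w,\Aa)$ and $S^4_1(w,\Aa)$ are the ambient manifolds of $\Aa$ and of its Gluck twin. Let $\mathfrak s$ be the spin structure that $Y$ inherits from $S^4$.

\begin{lemma}\label{lem:transfer}
Let $F$ be an orientation-preserving diffeomorphism of $Y$. Suppose that $F(w)$ is freely homotopic to $w$, and that $F^*\mathfrak s-\mathfrak s\in H^1(Y;\Z_2)$ is nonzero on $w$. Then there is a diffeomorphism $Y_0(w,\Aa)\to Y_1(w,\Aa)$ that agrees with $F$ on $\partial Y$.
\end{lemma}

\begin{proof}
Homotopic circles in a 4--manifold are isotopic. So, after an isotopy supported in the interior of $Y$, the map $F$ fixes $w$ pointwise and acts on $\nu(w)=B^3\times S^1$ by a loop in $SO(3)$. This loop is essential, since otherwise $F^*\mathfrak s$ and $\mathfrak s$ would agree along $w$. After a further isotopy, $F=\tau$ on $\nu(w)$. Now restrict $F$ to $Y\setminus\operatorname{int}\nu(w)$ and extend it by the identity of $E_\Aa$.
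\end{proof}

\subsection{Summing with a projective plane}\label{subsec:sum}

Let $\Uu\subset S^4$ be either of the two unknotted projective planes, whose normal Euler numbers are $\pm2$. Its exterior is a linear disk bundle $\xi$ over $\RP^2$~\cite{Mas}, so its group is $\Z_2$. We position $\Uu$ inside $V$ as the connected sum of the core with a small unknotted projective plane. Then $m$ is a meridian of $\Uu$, and
\begin{equation}\label{eq:cap}
\pi_1(V\setminus\Uu)\cong\Z_2\text{ is generated by the image of }\pi_1(\partial V).
\end{equation}
The copies of $\Uu\subset V$ in $X=E_\Kk\cup_{\mathrm{id}}V$ and $X'=E_\Kk\cup_\tau V$ are $\Kk\#\Uu$ and $\Kk'\#\Uu$.

\begin{lemma}\label{lem:exteriors}
The exteriors of $\Kk\#\Uu$ and $\Kk'\#\Uu$ are diffeomorphic. The inclusion of $E_\Kk$ identifies the group of each with $\pi_1(E_\Kk)/\ncl{\mu^2}$.
\end{lemma}

\begin{proof}
The second claim follows from~\eqref{eq:cap} and van Kampen's theorem. For the first, the two exteriors are $Y_0(m,\Kk)$ and $Y_1(m,\Kk)$, where $Y=E_\Uu$. Let $F$ be multiplication by $-1$ in the fibers of $\xi$. It preserves the orientation of $Y$, and it preserves free homotopy classes because $\pi_1(Y)\cong\Z_2$.

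Let $\ell$ be a projective line in the zero section, so that $\ell$ is homotopic to $m$ and is fixed pointwise by $F$. The normal bundle of $\ell$ in $Y$ is $L\oplus\xi|_\ell$, where $L$ is the nontrivial line bundle normal to $\ell$ in $\RP^2$. On each normal 3--space, $F$ acts as the half-turn about the line $L$. Trivialize this normal bundle isometrically, identifying its fibers with the imaginary quaternions. The half-turn about a unit vector $u$ lifts to $u\in S^3=\mathrm{Spin}(3)$. A unit vector spanning $L$ returns as its negative after one trip around $\ell$, so our loop of half-turns is essential in $SO(3)$. Thus $F^*\mathfrak s-\mathfrak s$ is nonzero on $\ell$, hence on $m$, and Lemma~\ref{lem:transfer} applies.
\end{proof}

\subsection{Satellites with spun patterns}

Let $\Jj\subset S^4$ be the spin of a classical knot, and let $w$ be a circle in the interior of $E_\Jj$. Since $\Jj$ misses $\nu(w)$, it gives a 2--knot $\Jj_\varepsilon(w,\Aa)$ in $S^4_\varepsilon(w,\Aa)$. This is the \emph{satellite} with \emph{pattern} $(\Jj,w)$, and its \emph{companion} is $\Aa$ or the twin of $\Aa$.

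\begin{lemma}\label{lem:satellite}
If $w$ has odd linking number with $\Jj$, then $\Jj_1(w,\Aa)$ is the Gluck twin of $\Jj_0(w,\Aa)$.
\end{lemma}

\begin{proof}
We first recall Gluck's observation that $\tau$ extends over $E_\Jj$~\cite{Glu}. Let $T\subset B^3$ be the exterior of the knotted arc being spun, and let $R=T\cap\partial B^3$, so that
$$E_\Jj=(T\times S^1)\cup(R\times D^2).$$
The circle acts on $E_\Jj$ by rotating the second factors, and the orbit map $E_\Jj\to T$ induces an isomorphism of fundamental groups. On $\partial E_\Jj=S^2\times S^1$, the action rotates $S^2$. Since a meridian generates $H_1(T)$, the projection $\partial E_\Jj\to S^1$ extends to a smooth invariant map $\phi\colon E_\Jj\to S^1$. Define $F(u)=\phi(u)\cdot u$. This is a diffeomorphism of $E_\Jj$ that restricts to $\tau$ on the boundary. It covers the identity of $T$, so it preserves all free homotopy classes of loops.

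By Lemma~\ref{lem:parity}, $F^*\mathfrak s-\mathfrak s$ is the nonzero element of $H^1(E_\Jj;\Z_2)$, so it is nonzero on $w$. Lemma~\ref{lem:transfer}, with $Y=E_\Jj$, now gives a diffeomorphism between the exteriors of the two satellites that restricts to $\tau$ on the boundary, as desired.
\end{proof}

\section{An invariant of projective planes}\label{sec:invariant}

In this section, we define the maps to $\uB G$ described in the introduction and prove Theorem~\ref{thm:criterion}.

\subsection{Proper actions}

Let $G$ be a discrete group. A $G$--CW complex is \emph{proper} if its point stabilizers are finite. We need the following standard facts, for which we refer to~\cite[Section~1]{Luc}. The first is proved by extending maps one orbit of cells at a time.

\begin{proposition}\label{prop:universal}
Let $Z$ be a $G$--CW complex in which the fixed set of every finite subgroup is contractible. Then every proper $G$--CW complex admits a $G$--map to $Z$, and this map is unique up to $G$--homotopy. Moreover, there exists such a $Z$ that is itself proper.
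\end{proposition}

A proper $Z$ of this kind is unique up to $G$--homotopy equivalence and is denoted $\uE G$. We write $\uB G=\uE G/G$. An isomorphism $\theta\colon G_0\to G_1$ gives a $\theta$--equivariant map $\uE G_0\to\uE G_1$, and hence a homotopy equivalence $\theta_*\colon\uB G_0\to\uB G_1$ that is well-defined up to homotopy.

\begin{definition}
A map $r\colon\uB G\to S^3$ is \emph{characteristic} if, for each automorphism $\theta$ of $G$, the map $r\circ\theta_*$ is homotopic either to $r$ or to $r$ followed by a reflection of $S^3$.
\end{definition}

Note that a homotopy equivalence $\uB G\to S^3$ is automatically characteristic.

\subsection{The map associated to a surface}

Let $\Ss$ be a closed, connected surface in a homotopy 4--sphere $X$, with group $G$, and suppose that a meridian of $\Ss$ has finite order in $G$. The universal cover of $X\setminus\Ss$ has a unique completion to a branched cover $\widehat X\to X$~\cite{Fox}. A triangulation of $(X,\Ss)$ lifts to $\widehat X$, and each nontrivial point stabilizer is generated by a meridian. So $\widehat X$ is a proper $G$--CW complex with quotient $X$.

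\begin{definition}
We write $\rho_\Ss\colon X\to\uB G$ for the quotient of a $G$--map $\widehat X\to\uE G$. It is well-defined up to homotopy.
\end{definition}

\begin{lemma}\label{lem:natural}
Let $h\colon(X_0,\Ss_0)\to(X_1,\Ss_1)$ be a homeomorphism of such pairs, inducing an isomorphism $\theta$ of their groups. Then $\rho_{\Ss_1}\circ h\simeq\theta_*\circ\rho_{\Ss_0}$.
\end{lemma}

\begin{proof}
By uniqueness of completions, $h$ lifts to a $\theta$--equivariant homeomorphism $\widehat X_0\to\widehat X_1$. Both sides of the formula are therefore quotients of $\theta$--equivariant maps $\widehat X_0\to\uE G_1$, where $G_1$ is the group of $\Ss_1$. Any two such maps are equivariantly homotopic, by Proposition~\ref{prop:universal}.
\end{proof}

Now let $\Kk\subset X$ be a 2--knot, and let $G=\pi_1(E_\Kk)/\ncl{\mu^2}$. Take the regular cover of $E_\Kk$ with deck group $G$, and crush each of its boundary components to a point. The new points have stabilizers conjugate to $\langle\mu\rangle\cong\Z_2$, so the result is a proper $G$--CW complex $\widehat E_\Kk$ with quotient $E_\Kk/\partial E_\Kk$.

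\begin{definition}
We write $q_\Kk\colon E_\Kk/\partial E_\Kk\to\uB G$ for the quotient of a $G$--map $\widehat E_\Kk\to\uE G$.
\end{definition}

\begin{lemma}\label{lem:factor}
Up to homotopy, $\rho_{\Kk\#\Uu}$ and $\rho_{\Kk'\#\Uu}$ are both obtained by crushing the cap and then applying $q_\Kk$.
\end{lemma}

\begin{proof}
Let $\widehat X$ be the branched cover associated to $\Kk\#\Uu$. By Lemma~\ref{lem:exteriors}, the preimage of $E_\Kk$ in $\widehat X$ is the regular cover with deck group $G$. By~\eqref{eq:cap}, each component of the preimage of $V$ contains exactly one boundary component of this cover. Crushing each component of the preimage of $V$ to a point therefore gives a $G$--map $\widehat X\to\widehat E_\Kk$. Its composition with $\widehat E_\Kk\to\uE G$ may be used to define $\rho_{\Kk\#\Uu}$. The same argument applies in $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
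Part~(1) is Lemma~\ref{lem:exteriors}. For part~(2), apply Lemma~\ref{lem:parity} to $f=r\circ q_\Kk$. Together with Lemma~\ref{lem:factor}, it shows that exactly one of
$$r\circ\rho_{\Kk\#\Uu}\colon X\to S^3\qquad\text{and}\qquad r\circ\rho_{\Kk'\#\Uu}\colon X'\to S^3$$
is null-homotopic. Suppose that $h\colon(X,\Kk\#\Uu)\to(X',\Kk'\#\Uu)$ is a homeomorphism. It induces an automorphism $\theta$ of $G$, and Lemma~\ref{lem:natural} gives
$$r\circ\rho_{\Kk'\#\Uu}\circ h\simeq r\circ\theta_*\circ\rho_{\Kk\#\Uu}.$$
Since $r$ is characteristic, the right side is homotopic to $r\circ\rho_{\Kk\#\Uu}$, possibly followed by a reflection. So one of our two maps is null-homotopic if and only if the other is, a contradiction.
\end{proof}

\section{Projective planes with a common exterior}\label{sec:construction}

In this section, we produce 2--knots that satisfy the hypothesis of Theorem~\ref{thm:criterion}. They are satellites of 3--twist spun knots. The purpose of the pattern is to protect the order three symmetry of the companion from the relation $\mu^2=1$.

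\subsection{The pattern and the companion}\label{subsec:pieces}

Let $\Jj$ be the spin of the torus knot $T_{3,5}$. Its group is $\langle x,y\mid x^3=y^5\rangle$, with meridian $\mu=x^{-1}y^2$. Let $w\subset E_\Jj$ be a circle representing $x$, so that $w$ has linking number $5$ with $\Jj$. Put
$$H=\pi_1(E_\Jj)/\ncl{\mu^2}=\langle x,y\mid x^3=y^5,\ (x^{-1}y^2)^2=1\rangle.$$

\begin{lemma}\label{lem:H}
The group $H$ is finite. The element $x\in H$ has order $12$, its cube is central, and $H/\langle x^3\rangle\cong A_5$.
\end{lemma}

\begin{proof}
The kernel of $H\to\Z_2$ is the fundamental group of the double cover of $S^3$ branched along $T_{3,5}$. This cover is the Poincar\'e sphere, so $|H|=240$. The element $x^3=y^5$ is central, and the quotient by it is the $(2,3,5)$ triangle group $A_5$, generated by $x^{-1}$ and $y^2$. Thus $x^3$ has order $4$. Since $x$ has order $3$ in $A_5$, it has order $12$ in $H$.
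\end{proof}

Next, let $k$ be a hyperbolic knot other than the figure-eight. By the orbifold theorem~\cite{BP}, the orbifold with underlying space $S^3$ and cone angle $2\pi/3$ along $k$ is hyperbolic. Write it as $\HH^3/\Gamma$, and write the 3--fold cyclic branched cover of $k$ as $N=\HH^3/\Lambda$. Choose $p\in\HH^3$ lying over a point of $k$. The stabilizer of $p$ is generated by a rotation $\sigma$ of order three, and $\Gamma=\Lambda\rtimes\langle\sigma\rangle$. Let $\HH^3_\circ$ be the complement of a $\Gamma$--invariant family of small open balls centered on the orbit $\Gamma p=\Lambda p$.

Let $\Aa\subset S^4$ be the 3--twist spin of $k$. By Zeeman's theorem~\cite{Zee}, $E_\Aa$ is the mapping torus of a generator of the covering group, acting on the punctured manifold $\HH^3_\circ/\Lambda\subset N$. Hence the universal cover of $E_\Aa$ is $\HH^3_\circ\times\R$. For a suitable choice of $\sigma$, the group $\pi_1(E_\Aa)=\Lambda\rtimes\langle t\rangle$ acts on it by
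$$\lambda(u,s)=(\lambda u,s)\qquad\text{and}\qquad t(u,s)=(\sigma u,s+1).$$
Here $t$ generates the stabilizer of the boundary component surrounding $p$, so it is a meridian of $\Aa$. The element $t^3$ is central, and we put
$$\Delta=\pi_1(E_\Aa)/\langle t^{12}\rangle=\Lambda\rtimes\Z_{12}\cong\Gamma\times\Z_4,$$
where the factor $\Z_4$ is generated by $t^3$. The group $\Delta$ acts on $\HH^3$ through $\Gamma$.

Finally, define
$$\Kk_k=\Jj_0(w,\Aa),\qquad\Kk_k'=\Jj_1(w,\Aa),\qquad\Pp_k=\Kk_k\#\Uu,\qquad\Pp_k'=\Kk_k'\#\Uu,$$
where $\Uu$ has normal Euler number $e$, and the gluings are oriented so as to identify $x$ with $t$.

\subsection{Proof of Theorem~\ref{thm:main}}

The proof consists of four lemmata. We begin with the ambient manifolds.

\begin{lemma}\label{lem:standard}
The 2--knots $\Kk_k$ and $\Kk_k'$ are Gluck twins, and both of their ambient manifolds are diffeomorphic to $S^4$.
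\end{lemma}

\begin{proof}
They are twins by Lemma~\ref{lem:satellite}, since $w$ has linking number $5$ with $\Jj$. Their ambient manifolds are $S^4$ and the result of Gluck surgery on $\Aa$. Gordon proved that Gluck surgery on a twist spun knot gives a manifold diffeomorphic to $S^4$~\cite{Gor}.
\end{proof}

From now on we write $\Kk=\Kk_k$ and $G=\pi_1(E_\Kk)/\ncl{\mu^2}$. By van Kampen's theorem, $\pi_1(E_\Kk)$ is obtained from $\pi_1(E_\Jj)*\pi_1(E_\Aa)$ by setting $x=t$. Killing $\mu^2$ turns the first factor into $H$, which forces $t^{12}=1$. Since $x\in H$ and $t\in\Delta$ both have order exactly $12$, we obtain an amalgamated product
\begin{equation}\label{eq:amalgam}
G=H*_C\Delta,\qquad\text{where }C=\langle x\rangle=\langle t\rangle\cong\Z_{12}.
\end{equation}

Let $Z$ be the space obtained from the Bass--Serre tree of~\eqref{eq:amalgam} by replacing each vertex $g\Delta$ with a copy of $\HH^3$. Precisely, $Z$ is the union of
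$$G/H,\qquad(G/C)\times[0,1],\qquad\text{and}\qquad G\times_\Delta\HH^3,$$
with $(gC,0)$ glued to $gH$ and $(gC,1)$ glued to $[g,p]$. This makes sense because $C$ fixes $p$. The quotient $Z/G$ is $S^3=\HH^3/\Gamma$ with an interval attached at one end. Let $r\colon Z/G\to S^3$ be the map that collapses this interval.

\begin{lemma}\label{lem:model}
The space $Z$ is a model for $\uE G$, and $r\colon\uB G\to S^3$ is characteristic.
\end{lemma}

\begin{proof}
A triangulation of $(S^3,k)$ with the image of $p$ as a vertex makes $Z$ a $G$--CW complex. It is proper, because $H$ is finite and $\Delta$ acts on $\HH^3$ with finite stabilizers. A finite subgroup of $G$ fixes a nonempty subtree of the Bass--Serre tree. Its fixed set in $Z$ is obtained from that subtree by replacing some vertices with fixed sets of finite groups of isometries of $\HH^3$. These sets are nonempty and convex, so the fixed set in $Z$ is contractible. Finally, $r$ is a homotopy equivalence, so it is characteristic.
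\end{proof}

\begin{lemma}\label{lem:degree}
The map $r\circ q_\Kk$ has degree $15$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:universal}, we may compute with any $G$--map $\widehat E_\Kk\to Z$. Insert a collar along the gluing region, and write
$$E_\Kk=W\cup\big(S^2\times S^1\times[0,1]\big)\cup E_\Aa,\qquad\text{where }W=E_\Jj\setminus\operatorname{int}\nu(w).$$
The fundamental groups of the three pieces have images $H$, $C$, and $\Delta$ in $G$. In the regular cover with deck group $G$, the components of their preimages are therefore indexed by $G/H$, $G/C$, and $G/\Delta$, and they meet in the pattern of the Bass--Serre tree.

Send each component over $W$ to the corresponding point of $G/H\subset Z$, and project each component over the collar onto the corresponding interval. The component over $E_\Aa$ with stabilizer $\Delta$ is $\HH^3_\circ\times(\R/12\Z)$. Choose a $\Gamma$--equivariant map $\kappa\colon\HH^3_\circ\to\HH^3$ that stretches a thin collar of each boundary sphere radially over the deleted ball, crushes that sphere to the center, and is the identity elsewhere. The map $(u,s)\mapsto\kappa(u)$ is $\Delta$--equivariant, and it sends the boundary component with stabilizer $C$ to $p$. Extend it $G$--equivariantly to the other components over $E_\Aa$. These three definitions agree where they overlap. Since $\partial E_\Kk\subset W$, they give a $G$--map $\widehat E_\Kk\to Z$.

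Let $u\in\HH^3$ be a point with trivial stabilizer in $\Gamma$, lying outside the balls and their collars. Its image in $S^3$ is a regular value of the resulting map $E_\Kk/\partial E_\Kk\to S^3$. The preimage of this value is the image $c$ of $\Gamma u\times\R$ in $E_\Aa$. The set $\Gamma u/\Lambda$ consists of three points, which the monodromy permutes cyclically. So $c$ is a single circle that winds three times around the mapping torus. In $H_1(E_\Kk)$ we have
$$\pm[c]=3[t]=3[x]=15[\mu].$$
The class $[c]$ is Poincar\'e dual to the pullback of a generator of $H^3(S^3)$, so the degree is $15$.
\end{proof}

\begin{lemma}\label{lem:distinct}
Each of the groups $\Delta$ and $G$ determines $k$ up to mirror image.
\end{lemma}

\begin{proof}
By Mostow rigidity, $\Gamma$ determines the orbifold $\HH^3/\Gamma$, and hence the unoriented pair $(S^3,k)$. The quotient of $\Delta$ by its center is $\Gamma$, which proves the claim for $\Delta$.

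The element $x^3=t^3$ is central in $G$, and the quotient by it is $\overline G=A_5*_{\Z_3}\Gamma$. The center of this amalgam lies in the center of $A_5$, so it is trivial. Thus $\overline G$ is the quotient of $G$ by its center. The group $\Gamma$ is one-ended, since it acts properly and cocompactly on $\HH^3$. A finitely generated one-ended group fixes a vertex whenever it acts on a tree with finite edge stabilizers, and an infinite group fixes at most one vertex of such a tree. It follows that the maximal finitely generated one-ended subgroups of $\overline G$ are exactly the conjugates of $\Gamma$. So $G$ determines $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:standard}, we may identify the ambient manifolds of $\Pp_k$ and $\Pp_k'$ with the standard $S^4$, preserving orientations. Both planes then have normal Euler number $e$, and they are the sums of $\Uu$ with a pair of Gluck twins. Part~(1) follows from Theorem~\ref{thm:criterion}(1). By Lemmata~\ref{lem:model} and~\ref{lem:degree}, the hypothesis of Theorem~\ref{thm:criterion}(2) holds, which gives part~(2). Part~(3) is Lemma~\ref{lem:distinct}.
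\end{proof}

\subsection{Branched covers and diagrams}

The first corollary uses another of the caps treated in~\cite{GM}, namely the rational homology ball $B$ of the $(\pm4)$--rational blowdown. Ignoring orientations, $B$ is the disk bundle over $\RP^2$ with orientable total space and Euler number $\pm1$. Fintushel and Stern showed that every diffeomorphism of $\partial B=L(4,1)$ extends over $B$~\cite{FS}.

\begin{proof}[Proof of Corollary~\ref{coro:cover}]
Identify the two exteriors with a single manifold $E$. Since $H_1(E)\cong\Z_2$, it has a unique connected double cover $\widetilde E$. Away from its fixed set, each involution is smoothly conjugate to the deck transformation of the interior of $\widetilde E$. Passing to a branched double cover halves the normal Euler number, so each branched cover is a union of $\widetilde E$ and $B$. By the extension property of $B$, the two unions are diffeomorphic. A topological conjugacy between the involutions would descend to a homeomorphism $(S^4,\Pp_k)\to(S^4,\Pp_k')$, contradicting Theorem~\ref{thm:main}.
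\end{proof}

A surface in bridge position is described by a \emph{shadow diagram}~\cite{MZ2}. This is a trisection diagram together with three colored systems of arcs, which are the projections to $\Sigma$ of the trivial tangles in the three handlebodies. Given a doubly pointed diagram $\DD$, choose three arcs from $\mathbf x_-$ to $\mathbf x_+$ that miss $\alpha$, $\beta$, and $\gamma$, respectively, and that arrive at $\mathbf x_+$ in counterclockwise order. Shorten them so that they end at the vertices of a small triangle about $\mathbf x_+$. Add the sides of this triangle as new arcs, giving each side the color of the arc that ends at the opposite vertex. The result is $\DD^\triangle$.

\begin{proof}[Proof of Corollary~\ref{coro:diagrams}]
The two unknotted projective planes have 2--bridge trisections with respect to the genus zero trisection of $S^4$~\cite{MZ1}. Their shadow diagrams are the two mirror-image colorings of the edges of a tetrahedron in which each color is given to one pair of opposite edges. The diagram $\DD^\triangle$ is the connected sum of $\DD$ with one of these, taken at $\mathbf x_+$ and at a vertex of the tetrahedron. Which of the two occurs is fixed by our convention on the cyclic order. So if $\DD$ describes $\Kk$, then $\DD^\triangle$ describes $\Kk\#\Uu$, and by Theorem~\ref{thm:GM}, $(\DD')^\triangle$ describes $\Kk'\#\Uu$ with the same $\Uu$. The exteriors are diffeomorphic by Theorem~\ref{thm:criterion}(1). For the last claim, take $\DD$ to be a diagram for $\Kk_k$, using the clockwise convention instead if the other sign of $e$ is wanted.
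\end{proof}

\section{Examples}\label{sec:examples}

We first explain why the classical examples of inequivalent Gluck twins do not satisfy our criterion, and we then give two extensions of Theorem~\ref{thm:main}.

\begin{example}\label{ex:classical}
If $\Kk$ is an $n$--twist spun knot with $n$ odd, as in~\cite{Gor}, then $\mu^n$ is central in its group. Killing $\mu^2$ makes $\mu$ central, so $G\cong\Z_2$. If $\Kk$ is a Cappell--Shaneson knot, then its group is $\Z^3\rtimes_M\Z$ for a matrix $M$ without eigenvalues $\pm1$. In this case $G\cong\operatorname{coker}(M^2-I)\rtimes\Z_2$ is again finite. In both cases $\uB G$ is contractible, and $q_\Kk$ carries no information.
\end{example}

\begin{example}
Let $k=5_2$, and let $\pi$ be its group, with meridian $t$. The common group of $\Pp_k$ and $\Pp_k'$ is obtained from $\pi*\langle y\rangle$ by making $t^3$ central and imposing the relations
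$$t^3=y^5\qquad\text{and}\qquad(t^{-1}y^2)^2=1.$$
The figure-eight knot also gives a pair of inequivalent planes with a common exterior. Its orbifold of order three is Euclidean, and Lemmata~\ref{lem:standard}--\ref{lem:degree} hold with $\R^3$ in place of $\HH^3$.
\end{example}

\begin{example}
The only property of $\Uu$ used in the proof of Theorem~\ref{thm:criterion}(2) is that its group is $\Z_2$. If $\Ss\subset S^4$ is any closed, connected surface with cyclic group, then $\Uu\#\Ss$ has this property as well. It follows that no homeomorphism of $S^4$ takes $\Pp_k\#\Ss$ to $\Pp_k'\#\Ss$. In particular, our planes remain inequivalent after the addition of any number of trivial handles and cross-caps.
\end{example}

Finally, we show that the construction can absorb an arbitrary 2--knot.

\begin{proposition}
Let $\Ll\subset S^4$ be a 2--knot. For all but finitely many of the knots $k$ in Theorem~\ref{thm:main}, the plane $\Ll\#\Pp_k$ shares its exterior with a projective plane in a homotopy 4--sphere, and the two pairs are not homeomorphic.
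\end{proposition}

\begin{proof}
We apply Theorem~\ref{thm:criterion} to $\Kk=\Ll\#\Kk_k$, which is the satellite of $\Aa$ with pattern $(\Ll\#\Jj,w)$. In place of~\eqref{eq:amalgam} we have
$$G=H_\Ll*_C\Delta,\qquad\text{where }H_\Ll=\big(\pi_1(E_\Ll)/\ncl{\mu^2}\big)*_{\Z_2}H.$$
Form $Z$ as before, with $H_\Ll$ in place of $H$. It need not be proper, but finite subgroups still have contractible fixed sets. So Proposition~\ref{prop:universal} gives a map $r\colon\uB G\to Z/G\to S^3$, and the proof of Lemma~\ref{lem:degree} shows that $r\circ q_\Kk$ has degree $15$. It remains to check that $r$ is characteristic.

By Dunwoody's accessibility theorem~\cite{Dun}, the finitely presented group $H_\Ll$ splits as a finite graph of groups with finite edge groups and with finite or one-ended vertex groups. The finite subgroup $C$ is conjugate into a vertex group, so attaching $\Delta$ gives a splitting of $G$ of the same kind. Its underlying graph is a tree, since $H_1(G)$ is finite. By Lemma~\ref{lem:distinct}, for all but finitely many $k$, the group $\Delta$ is isomorphic to no other vertex group $G_v$. As in the proof of that lemma, an automorphism $\theta$ of $G$ permutes the conjugacy classes of the one-ended vertex groups. It therefore preserves the class of $\Delta$.

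As in Lemma~\ref{lem:model}, we can assemble $\uE G$ by joining copies of the spaces $\uE G_v$ with intervals. Thus $\uB G$ is homotopy equivalent to the wedge of the spaces $\uB G_v$. Both $r$ and $r\circ\theta_*$ restrict to homotopy equivalences on $\uB\Delta\simeq S^3$. Both are null-homotopic on every other summand $\uB G_v$, by the uniqueness in Proposition~\ref{prop:universal}, because $G_v$ and $\theta(G_v)$ each fix a point of $Z$. A map from a wedge to $S^3$ is determined up to homotopy by its restrictions to the summands. So $r$ is characteristic.
\end{proof}

Every plane constructed here is the sum of a 2--knot with $\Uu$, and every one has an infinite group. Hughes, Kim, Miller, and Nahm have recently shown that not all projective planes in $S^4$ are such sums~\cite{HKMN}. This leaves the following question.

\begin{question}
Are there inequivalent projective planes in $S^4$ with a common exterior whose group is finite? Are there such planes, neither of which is the sum of a 2--knot with an unknotted projective plane?
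\end{question}

\end{document}
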